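\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\diam}{\operatorname{diam}}

\title{Random walks on random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponents that govern simple random walk on a uniform random connected labeled planar graph with $n$ vertices. The mixing, hitting and cover times are $n^{1+o(1)}$. For $t$ a power of $n$ up to $n$, the return probability after $2t$ steps is $t^{-1+o(1)}$, and the distance traveled in $t$ steps is $t^{1/4+o(1)}$. We also prove the last two estimates for the uniform infinite planar quadrangulation, which confirms the exponent conjectured by Benjamini and Curien (Geom.\ Funct.\ Anal.\ 2013). The proofs combine the decomposition into networks and 3-connected components with a new coupling between random maps and the Brownian sphere.
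\end{abstract}

\section{Introduction and summary of results}

Random planar graphs have been studied intensively since Gim\'enez and Noy \cite{GN} found the asymptotic number of planar graphs; a survey is \cite{Noy}. There are results on the maximum degree \cite{MR}, the largest 3-connected component \cite{GNR}, the diameter \cite{CFGN} and the local limit \cite{St}. Much less is known about simple random walk. The local limit is recurrent \cite{GGN,St}, but as far as we know the exponents of the mixing time, the return probability and the displacement have not been determined.

We determine these exponents here, for planar graphs and for quadrangulations. Throughout, $G_n$ is chosen uniformly among the connected simple planar graphs on $\{1,\dots,n\}$. We write $d$ for graph distance, $(X_t)$ for simple random walk and $p_t(u,v)$ for its transition probabilities. An event holds with high probability (w.h.p.) if its probability tends to 1.

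We follow the plan used by Noy, Requil\'e and Ru\'e \cite{NRR} for triangles in cubic planar graphs, which builds on \cite{BKLM}. A parameter is first analyzed on 3-connected graphs, where planar maps are available, and is then carried through the substitution of networks for edges. This plan has been applied to distances in \cite{CFGN,AFL}. It suits electrical quantities well, because a network acts on the rest of the graph only through its two poles. We also use the abundance of pendant subgraphs, such as the cherries of \cite{NRR}. Pendant copies of growing size turn estimates that hold w.h.p.\ for one large map into estimates with superpolynomially small error for smaller maps.

The main new ingredient is a coupling under which a random quadrangulation with $n$ faces and the Brownian sphere agree at all scales, up to factors $n^{o(1)}$. The idea of comparing a map with a continuum model in this way is due to Gwynne, Holden and Sun \cite{GHS}. Their coupling requires an encoding by a two-dimensional walk with independent steps, whereas ours uses labeled trees. We then rely on known results on the conformal structure of the Brownian sphere, stated in Lemma~\ref{lem:sphere}.

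\subsection{Results on planar graphs}

We begin with global parameters. Relaxation and mixing times refer to the lazy walk.

\begin{theorem}\label{thm:global}
For every $\varepsilon>0$, w.h.p.\ the effective resistance between any two vertices of $G_n$ is at most $n^{\varepsilon}$, and the relaxation time, the mixing time, the maximal hitting time and the cover time of $G_n$ all lie between $n^{1-\varepsilon}$ and $n^{1+\varepsilon}$.
\end{theorem}

The lower bounds follow from \cite{ST,MR}. The best upper bounds we know of come from the diameter estimate in \cite{CFGN}: they are $n^{1/4+o(1)}$ for the resistance and $n^{5/4+o(1)}$ for the four times.

The second result says that the spectral dimension is two and the walk dimension is four.

\begin{theorem}\label{thm:local}
Let $\eta>0$, let $t=t(n)$ be an integer with $n^\eta\le t\le n$, and let $X_0$ be a uniform vertex of $G_n$. Then, in probability,
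$$
\frac{\log p_{2t}(X_0,X_0)}{\log t}\to-1,\qquad
\frac{\log d(X_0,X_t)}{\log t}\to\frac14,\qquad
\frac{\log \max_{s\le t}d(X_0,X_s)}{\log t}\to\frac14 .
$$
\end{theorem}

Both theorems also hold for the largest component of a uniform planar graph. That component misses $O(1)$ vertices in probability \cite{GNR}, and it is uniform given its vertex set.

\subsection{Results on planar maps}

The uniform infinite planar quadrangulation (UIPQ) is the local limit of uniform rooted quadrangulations. Benjamini and Curien \cite{BC} proved that the walk on it has displacement at most $t^{1/3}$, up to logarithmic factors, and conjectured that the correct exponent is $1/4$.

\begin{theorem}\label{thm:uipq}
Let $X_0$ be the root vertex of the UIPQ. Almost surely, as $t\to\infty$,
$$
p_{2t}(X_0,X_0)=t^{-1+o(1)},\qquad \max_{s\le t}d(X_0,X_s)=t^{1/4+o(1)} .
$$
\end{theorem}

For the uniform infinite loopless triangulation this is a theorem of Gwynne and Miller \cite{GM} and Gwynne and Hutchcroft \cite{GH}; see also Lee \cite{Lee}. Those proofs rest on \cite{GHS} and do not cover quadrangulations. The recent preprints \cite{OA1,OA2} obtain scaling limits for the walk on FK--Ising and tree-weighted maps, which belong to other universality classes. Our method gives exponents only: we do not show that the corrections are powers of a logarithm.

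Finally we treat two families of finite maps. The second one is the family of rooted convex polyhedra.

\begin{theorem}\label{thm:maps}
Theorems \ref{thm:global} and \ref{thm:local} hold for uniform rooted quadrangulations with $n$ faces, and for uniform rooted 3-connected maps with $n$ edges. In both cases the bound on resistances fails with probability $O(n^{-A})$ for every $A$.
\end{theorem}

\section{Preliminaries}

Here we fix notation and recall the tools used later. The letter $c$ denotes positive constants that may change from line to line.

\paragraph{Random walks and resistances.}
We refer to \cite{LP} for standard facts. Let $G$ be a finite connected multigraph with $v(G)$ vertices and $e(G)$ edges, and let $B(u,r)$ denote its closed balls. For a function $f$ from $V(G)$ to a Euclidean space, put $\En(f)=\sum_{uv\in E(G)}\|f(u)-f(v)\|^2$. The effective resistance $\Res(u,v)$ is the supremum of $(f(u)-f(v))^2/\En(f)$ over non-constant real $f$. It is a metric, and $\Res\le d$. We say that $G$ is \emph{$L$-good} if the following hold.
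\begin{itemize}
\item[(G1)] All degrees are at most $L$, and $|B(u,r)|\le Lr^4$ for all $u$ and all $r\ge1$.
\item[(G2)] $\Res(u,v)\le L$ for all $u,v$.
\item[(G3)] For every $r\ge1$ there is a function $\Phi$ from $V(G)$ to a Euclidean space such that $\En(\Phi)\le L\,e(G)\,r^{-4}$, and $\|\Phi(u)-\Phi(v)\|\ge1$ whenever $d(u,v)\ge r$.
\end{itemize}
For $r\le L^{1/4}/2$, condition (G3) is met by sending the vertices to orthonormal vectors. We call this the \emph{trivial choice}; its energy is at most $2e(G)$.

\begin{lemma}\label{lem:walk}
Suppose $G$ has degrees at most $L$ and satisfies (G2) and (G3). Let $\pi$ be the stationary law. For $2\le t\le4e(G)$, $r\ge1$ and all vertices $u,v$,
$$
p_t(u,v)\le\frac{cL^3}{t},\qquad
\pr_\pi\Big(\max_{s\le t}d(X_0,X_s)\ge r\Big)\le\frac{cLt}{r^4},\qquad
p_{2t}(u,u)\ge\frac{\pr_u(X_t\in B(u,r))^2}{L\,|B(u,r)|}.
$$
\end{lemma}

\begin{proof}
Let $\mu$ be the spectral measure at $u$, so that $p_k(u,u)=\int\lambda^k\,d\mu$. The integral $\int_{\lambda<1}d\mu/(1-\lambda)$ equals $\pi(u)$ times the mean hitting time of $u$ from $\pi$. By the commute time identity it is at most $L\deg(u)\le L^2$. Since $p_{2k-1}(u,u)\ge0$, and $\lambda^{2k-1}(1-\lambda)\le1/(2k)$ on $[0,1]$,
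$$
p_{2k}(u,u)\le\int|\lambda|^{2k-1}d\mu\le2\int_{\lambda>0}\lambda^{2k-1}d\mu\le2\pi(u)+L^2/k .
$$
Reversibility and Cauchy--Schwarz now give the first bound.

For the second bound we use Markov type, as in \cite{GH,Lee}. A stationary reversible chain satisfies \cite{NPSS}
$$
\ex\max_{s\le t}\|\Phi(X_s)-\Phi(X_0)\|^2\le ct\,\ex\|\Phi(X_1)-\Phi(X_0)\|^2 .
$$
The last expectation equals $\En(\Phi)/e(G)$, so (G3) and Markov's inequality apply. The third bound is Cauchy--Schwarz applied to $p_{2t}(u,u)=\sum_vp_t(u,v)^2\deg(u)/\deg(v)$.
\end{proof}

A function $g\colon V(G)\to V(G')$ is an \emph{$L$-map} if each edge $uv$ of $G$ can be assigned a path in $G'$ from $g(u)$ to $g(v)$ of length at most $L$, with each edge of $G'$ used at most $L$ times. In that case
\begin{equation}\label{eq:Lmap}
\En_G(f\circ g)\le L^2\En_{G'}(f),\qquad d_{G'}(gu,gv)\le L\,d_G(u,v),\qquad \Res_{G'}(gu,gv)\le L^2\Res_G(u,v).
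\end{equation}
A graph $K$ with $V(K)\subseteq V(G)$ is an \emph{$L$-retract} of $G$ if the inclusion is an $L$-map and some $L$-map from $G$ to $K$ fixes $V(K)$ pointwise.

\begin{lemma}\label{lem:inherit}
Let a simple graph $K$ be an $L$-retract of an $L$-good graph $G$, with $e(G)\le L\,e(K)$. Then $K$ is $L^8$-good.
\end{lemma}

\begin{proof}
The inclusion shows that degrees in $K$ are at most $L^2$ and that $B_K(u,r)\subseteq B_G(u,Lr)$. The retraction gives $\Res_K\le L^2\Res_G$ and $d_K\le Ld_G$. For (G3), restrict to $K$ the function that $G$ provides for the radius $\max(1,r/L)$, and apply \eqref{eq:Lmap}.
\end{proof}

\paragraph{Planar maps and labeled trees.}
To a rooted map $M$ corresponds a rooted quadrangulation $Q(M)$. It has a black vertex for each vertex of $M$, a white vertex for each face, and an edge for each corner.

A \emph{labeled tree} is a rooted plane tree with integer labels $\ell$ that differ by at most 1 along edges. Join each corner to its \emph{successor}, the next corner in the cyclic contour order whose label is smaller by one. Corners of minimal label are joined to an extra vertex $\partial$ instead. The new edges form a quadrangulation; this is the Cori--Vauquelin--Schaeffer construction \cite{CS}. If a cyclic interval $I$ of corners starts at $u$ and ends at $v$, then
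\begin{equation}\label{eq:schaeffer}
d(u,v)\le\ell(u)+\ell(v)-2\min\nolimits_I\ell+2 .
\end{equation}
Trees with root label 1 and only positive labels are called \emph{well labeled}. They are in bijection with rooted quadrangulations, the root vertex being $\partial$.

Fix $a,b>0$ with $a^2+ab+b^2=1/2$. Call a vertex black if its label is even, and white otherwise. We generate a random labeled tree $T$ from a black root of label 0. A black vertex repeatedly does one of the following:
\begin{itemize}
\item it produces a child with the same label, with probability $a^2$;
\item it produces a child with label changed by $+1$ or by $-1$, with probability $b^2$ each;
\item it stops, with the remaining probability $a(a+2b)$.
\end{itemize}
White vertices do the same with $a$ and $b$ exchanged. The mean matrix
\begin{equation}\label{eq:mean}
\begin{pmatrix}\frac{a}{a+2b}&\frac{2b^2}{a(a+2b)}\\[3pt] \frac{2a^2}{b(b+2a)}&\frac{b}{b+2a}\end{pmatrix}
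\end{equation}
has Perron eigenvalue 1, so $T$ is finite. Given the colors, the label increments on bichromatic edges are independent uniform signs. Put
$$
z=b^3(b+2a),\qquad x=\frac{a^3(a+2b)}{b^3(b+2a)},\qquad \omega(M)=x^{v(M)-1}z^{e(M)} .
$$
A tree with $i$ black and $j$ white vertices has probability $(xz)^iz^j/a^2$. If the process starts from a white root, the probability is $(xz)^iz^j/b^2$. By Euler's formula, the well labeled tree of $Q(M)$ therefore has probability $z\,\omega(M)/b^2$.

By the formula of Arqu\`es \cite{Arq}, the total weight of rooted maps, including the map with no edges, is
\begin{equation}\label{eq:W}
W=\sum_M\omega(M)=\frac{1-2a^2-2b^2}{(1-a^2-2b^2)(1-b^2-2a^2)}=\frac{2}{1+3ab}.
\end{equation}
Moreover $\sum_Me(M)\,\omega(M)<\infty$, since labeled trees encode rooted quadrangulations with a marked vertex.

\paragraph{Networks.}
A \emph{network} is a graph or map with two poles that is 2-connected once an edge is added between the poles. Every block with at least three edges decomposes into a tree of polygons, bonds and 3-connected components, glued along virtual edges \cite{Tu2}. We call this its \emph{Tutte tree}.

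Let $K$ be a 3-connected component of a connected graph $G$. Then $G$ is obtained from $K$ by replacing each edge with a network, and attaching a rooted connected graph at each vertex of the resulting block. The \emph{piece} of a vertex of $K$ is the graph attached at that vertex. The \emph{piece} of an edge consists of the internal vertices of its network and the graphs attached to them. Let $g_K\colon V(G)\to V(K)$ send the piece of a vertex to that vertex, and the piece of an edge to a fixed endpoint of that edge.

\begin{lemma}\label{lem:retract}
If a connected plane multigraph $G$ has degrees at most $L$ and at most $L$ vertices on each face, then every 3-connected component $K$ is an $L$-retract of $G$ by means of $g_K$. If $Q(M)$ has degrees at most $L$, then every 3-connected component of $M$ is a $2L^2$-retract of $Q(M)$.
\end{lemma}

\begin{proof}
Assign to each edge of $K$ the path joining the poles of its network along an incident face. These paths are edge-disjoint and have length at most $L$. Conversely, $g_K$ sends each edge of $G$ to a vertex or an edge of $K$, and the edges sent onto a given edge all contain the same pole. This proves the first claim.

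For the second, note that $M$ is a $2L$-retract of $Q(M)$. Indeed, an edge of $M$ is assigned a path of length two through an incident face. In the other direction a face is sent to one of its vertices, and a corner is assigned a path along its face. Now compose the two retractions.
\end{proof}

In a map, the attached maps sit in the corners of the block, and there are two corners per edge. Let $y$ be the total weight of map networks with their corners filled, with weight $z$ per edge and $x$ per non-polar vertex. The root block of a map is a loop, a single edge, or an edge added to a network. Hence $W=1+zW^2(1+x+xy)$, as in \cite{Tu1}. From \eqref{eq:W} and the identity $z+xz=\frac14-3a^2b^2$ we get
\begin{equation}\label{eq:y}
y=\frac{3b^2}{4a(a+2b)} .
\end{equation}
For fixed $x$ the series $y$ is a rational function of $z$ and $W$. So a network drawn in proportion to its weight has a finite mean number of edges.

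For labeled planar graphs, let $C(x)$, $B(x)$ and $D(x)$ be the exponential generating functions of connected graphs, blocks and networks, and let $C^\bullet(x)=xC'(x)$. We use the following facts from \cite{BGW,GN}. The number of connected graphs is $c_n\sim c\,n^{-7/2}\rho^{-n}n!$. For some $\vartheta\in(0,1)$,
$$
x_0:=C^\bullet(\rho)=\frac{(1+3\vartheta)(1-\vartheta)^3}{16\vartheta^3},\qquad
y_0:=D(x_0)=\frac{3\vartheta^2}{(1-\vartheta)(1+3\vartheta)} .
$$
Finally, $x_0B''(x_0)<1$ and $D'(x_0)<\infty$. Substitution in the formulas above shows that
\begin{equation}\label{eq:match}
a/b=(1-\vartheta)/(2\vartheta)\quad\text{gives}\quad(x,y)=(x_0,y_0).
\end{equation}
With this choice, 3-connected components carry the same weights in maps and in graphs. The choice $a=b$ gives $(x,y,z)=(1,1/4,1/12)$.

\paragraph{The Brownian sphere.}
A Brownian excursion of duration $\sigma$ codes a real tree $\mathcal T$. Let $(Z_s)_{0\le s\le\sigma}$ be Brownian motion indexed by $\mathcal T$, read in contour order. Put $d^\circ(s,s')=Z_s+Z_{s'}-2\max_I\min_IZ$, where $I$ ranges over the two cyclic intervals between $s$ and $s'$. Let $d_S$ be the largest pseudometric below $d^\circ$ that vanishes on pairs of times coding the same point of $\mathcal T$. The quotient space $S$ is the Brownian sphere of volume $\sigma$ \cite{LG13,Mi}. Its volume measure is the image of Lebesgue measure. Labels and distances scale as $\sigma^{1/4}$.

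\begin{lemma}\label{lem:sphere}
For $\sigma=1$ the following hold almost surely.
\begin{enumerate}
\item $S$ is a compact geodesic space. Two points of $\mathcal T$ have the same image in $S$ only if they are coded by times $s,s'$ with $d^\circ(s,s')=0$.
\item $Z$ is H\"older continuous with every exponent less than $1/4$. For each $\zeta>0$ there is a random $c>0$ such that every ball of radius $r\le1$ has volume between $cr^{4+\zeta}$ and $c^{-1}r^{4-\zeta}$.
\item There is a homeomorphism $\varphi$ from $S$ to the round sphere $\Sph$ whose inverse is H\"older continuous with a deterministic exponent. For each $\zeta>0$ there is a random $c>0$ such that, for every ball $B$ of $S$, the set $\varphi(B)$ contains a disc of radius $c\,(\diam\varphi(B))^{1+\zeta}$.
\end{enumerate}
\end{lemma}

Parts 1 and 2 are due to Le Gall \cite{LG07,LG10}. For part 3, Miller and Sheffield \cite{MS} identify $S$ with the $\sqrt{8/3}$-Liouville quantum gravity sphere and prove H\"older continuity. The statement on balls is proved for the whole-plane Gaussian free field in \cite[Section 4]{GMS} and \cite[Section 4]{AFS}, in the following form. For a fixed compact set and $\zeta\in(0,1)$, with probability tending to 1 as $\delta\to0$, every metric ball in that set with Euclidean diameter $\delta'\le\delta$ contains a disc of radius $(\delta')^{1+\zeta}$.

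This property is local, and it is unaffected by adding a constant to the field. By local absolute continuity it holds on the quantum sphere away from the two marked points. These points are independent samples from the volume measure \cite{DMS}, so resampling them covers the whole sphere. Balls of diameter bounded below are handled by the uniform continuity of $\varphi$ and $\varphi^{-1}$.

\section{Proofs of the geometric estimates}

In this section $a$ and $b$ are arbitrary but fixed, and $Q$ is the quadrangulation of the random tree $T$. We call a graph \emph{$L$-regular} if the following hold.
\begin{itemize}
\item[(R1)] All degrees are at most $L$, and $r^4/L\le|B(u,r)|\le Lr^4$ whenever $1\le r\le\diam$.
\item[(R2)] All effective resistances are at most $L$.
\item[(R3)] For all $u$ and $r\ge1$ there is a real function $f$ with $\En(f)\le L$ that equals 1 on $B(u,r)$ and vanishes outside $B(u,Lr)$.
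\end{itemize}

\begin{proposition}\label{prop:regular}
Let $\varepsilon>0$. For large $N$, the tree $T$ can be defined on a probability space with an event $\mathcal A_N$ of probability at least $cN^{-1/2}$, such that the following holds. Conditionally on $\mathcal A_N$, w.h.p.\ $T$ has at least $\sqrt N$ black vertices and $Q$ is $N^\varepsilon$-regular.
\end{proposition}

The proof occupies Sections \ref{sec:cells} to \ref{sec:res}. Put $L=N^\varepsilon$. We write $X\lesssim Y$ if $X\le L^cY$ for large $N$, where $c$ does not depend on $\varepsilon$. Since $\varepsilon$ is arbitrary, it suffices to prove regularity with a constant $\lesssim1$.

\subsection{A common tree of cells}\label{sec:cells}

We cut $T$ and $\mathcal T$ into small cells, so that both families of cells are arranged along the same plane tree.

\medskip\noindent{\it Discrete cells.}
Delete from $T$ the edge between each black vertex and its parent. The components form a Galton--Watson tree. By \eqref{eq:mean} its mean offspring is 1. White vertices alone reproduce subcritically, so the size of a component and its number of children have exponential tails. Merge every component that has exactly one child with that child, and call the resulting subtrees \emph{cells}.

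The cells, with their colors, are independent and identically distributed, and their sizes still have exponential tails. They form a Galton--Watson tree whose offspring law $\xi$ has mean 1, has exponential tails, and satisfies $\xi(1)=0$.

\medskip\noindent{\it Continuous cells.}
Take an excursion under It\^o's measure, together with Poisson marks of rate 1 on $[0,\sigma]$, and condition on there being at least one mark. This gives a probability measure. The subtree of $\mathcal T$ spanned by the root and the marks is a planted critical binary Galton--Watson tree with independent exponential edge lengths \cite[Theorem 3.2.1]{DLG}.

We group its edges by a Skorokhod embedding. Choose $k\ge2$ with probability $k\xi(k)$, and declare the root edge active. Repeatedly take the leftmost active edge, add it to the cell, and activate its children, of which there are zero or two. Stop when the number of active edges is $0$ or $k$. This number is a simple random walk started at 1, so it reaches $k$ before $0$ with probability $1/k$. Hence the final number of active edges has law $\xi$. Each remaining active edge starts a new cell, built independently in the same way.

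The cells again form a Galton--Watson tree with offspring law $\xi$. The number of edges of a cell and its total length have all moments finite. Finally, add to each cell the unmarked branches of $\mathcal T$ that hang from it, and take the closure.

\medskip\noindent{\it The coupling.}
Generate the continuous cells first, and let $\tau$ be their tree. Given $\tau$, generate the colored discrete cells independently, each conditioned on its number of children. The labels will be chosen in Section \ref{sec:labels}. A node $\nu$ of $\tau$ now has a cell $V_\nu\subseteq V(T)$ and a cell $\mathcal T_\nu\subseteq\mathcal T$. Each has a \emph{top}, its point closest to the root.

Let $\mathcal A_N=\{N\le\sigma\le2N\}$, which has probability of order $N^{-1/2}$. From now on we condition on $\mathcal A_N$, and all assertions hold w.h.p. Events of unconditional probability $O(1/N)$ can thus be discarded. Given $\sigma$, the rescaled pair $(\mathcal T,Z)$ has the law of the case $\sigma=1$ and is independent of the marks.

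There are at most $3N$ marks, so $|\tau|\le6N$. A union bound over the first $6N$ nodes in depth-first order shows that every cell has at most $L$ vertices or edges, and at most $L$ children.

For a descending path $I$ of $|I|$ edges in $\tau$, consider the paths in $T$ and in $\mathcal T$ between the tops of its first and last cells. Let $A(I)$ be the number of bichromatic edges on the first path, and let $A'(I)$ be $\kappa^2$ times the length of the second. By the many-to-one formula, the expected number of paths of given length from a given node with a prescribed property is the probability of that property for a walk with independent steps. One step is obtained by biasing a pair of cells by their number of children and choosing a uniform child. The steps have all moments finite.

Choose $\kappa>0$ so that the steps of $A$ and $A'$ have the same mean $\alpha>0$. By Rosenthal's inequality, a deviation larger than $L\sqrt{|I|}$ has probability $O(L^{-p})$ for every $p$. A union bound over $O(N^2)$ starting nodes and lengths gives
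\begin{equation}\label{eq:clocks}
\big|A(I)-\alpha|I|\big|\le L\sqrt{|I|}\quad\text{and}\quad\big|A'(I)-\alpha|I|\big|\le L\sqrt{|I|}\qquad\text{for all }I .
\end{equation}

The contour of $\tau$ visits a sequence of nodes $\nu_1,\nu_2,\dots$ It cuts the contour of $T$ into consecutive non-empty intervals of corners $I_1,I_2,\dots$, with $I_k$ spent in $V_{\nu_k}$. Likewise it cuts $[0,\sigma]$ into consecutive closed intervals $J_1,J_2,\dots$, possibly reduced to points, with $J_k$ spent in $\mathcal T_{\nu_k}$.

Each $J_k$ contains at most $L$ marks, and gaps between marks have length $O(\log N)$. So $J_k$ has length $\lesssim1$. By Lemma \ref{lem:sphere} and scaling, the oscillation of $Z$ on $J_k$ is $\lesssim1$. A cell $\mathcal T_\nu$ is connected and is covered by at most $L+1$ such intervals. Therefore $Z$ oscillates by $\lesssim1$ on $\mathcal T_\nu$, and the image $S_\nu$ of $\mathcal T_\nu$ in $S$ has diameter $\lesssim1$.

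\subsection{Coupling of the labels}\label{sec:labels}

Along a path $I$, the labels of $T$ follow a simple random walk for $A(I)$ steps, while $\kappa Z$ follows a Brownian motion for time $A'(I)$. The two clocks differ by an amount of order $\sqrt{|I|}$. The next lemma, which uses the dyadic scheme of \cite{KMT}, shows that this costs little.

\begin{lemma}\label{lem:clock}
Let $(A_i)_{0\le i\le k}$ and $(A'_i)_{0\le i\le k}$ be non-decreasing sequences starting at 0, with $k\le6N$. Suppose that, for both sequences, the increment over any $h$ steps differs from $\alpha h$ by at most $L\sqrt h$. Then there are standard Brownian motions $\beta$ and $\beta'$ such that $\max_i|\beta(A_i)-\beta'(A_i')|\le L^2$ with probability $1-O(N^{-3})$.
\end{lemma}

\begin{proof}
Let $h_0$ be a large constant multiple of $L^2$, so that increments over $h\ge h_0/3$ steps are of order $h$. If $k<h_0$, any coupling will do. Otherwise put $\beta(A_k)=\sqrt{A_k}\,\gamma$ and $\beta'(A_k')=\sqrt{A_k'}\,\gamma$, with $\gamma$ standard normal. These values differ by $O(L|\gamma|)$.

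Now bisect intervals of indices as long as their length is at least $h_0$. For an interval $[i,j]$ of length $h$ with midpoint $m$, put
$$
\beta(A_m)=(1-\theta)\beta(A_i)+\theta\beta(A_j)+s\gamma,\qquad
\theta=\frac{A_m-A_i}{A_j-A_i},\qquad s^2=\theta(1-\theta)(A_j-A_i),
$$
with a new standard normal $\gamma$. Define $\beta'(A'_m)$ in the same way from $\theta'$, $s'$ and the same $\gamma$. Complete both processes with Brownian bridges.

The hypothesis gives $|\theta-\theta'|=O(L/\sqrt h)$ and $|s-s'|=O(L)$. With probability $1-O(N^{-3})$, all the variables $\gamma$ are at most $\log N$ in absolute value, and all increments of $\beta$ and $\beta'$ over $h$ steps are $O(\sqrt{h+h_0}\log N)$. The discrepancy at $m$ then exceeds the larger of the discrepancies at $i$ and $j$ by at most
$$
|\theta-\theta'|\,|\beta(A_j)-\beta(A_i)|+|s-s'|\,|\gamma|=O(L\log N).
$$
There are $O(\log N)$ levels, and the final intervals add $O(L\log N)$.
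\end{proof}

Join each internal node of $\tau$ to a child with the largest subtree. This partitions the nodes into \emph{heavy paths}, and a path from the root meets at most $1+\log_2|\tau|$ of them. Different heavy paths correspond to edge-disjoint paths in $T$, and to paths with disjoint interiors in $\mathcal T$.

Condition on the two unlabeled trees and their cells. If \eqref{eq:clocks} holds and $|\tau|\le6N$, we treat the heavy paths independently, as follows. We couple the increments of $\kappa Z$ with a Brownian motion $\beta$ by Lemma \ref{lem:clock}. We then couple $\beta$ with the signs on the bichromatic edges by the Koml\'os--Major--Tusn\'ady theorem \cite{KMT}, with error $O(\log N)$ except with probability $O(N^{-3})$. All other increments are sampled from their conditional laws. Both $T$ and $(\mathcal T,Z)$ then have the correct distributions.

A step from one heavy path to another takes place within one cell, so it changes both labels by $\lesssim1$. Adding the errors along a path from the root gives
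\begin{equation}\label{eq:labels}
|\ell(u)-\kappa Z_s|\lesssim1\qquad\text{for all $k$, all $u\in V_{\nu_k}$ and all $s\in J_k$.}
\end{equation}

\subsection{Comparison with the Brownian sphere}

Add $\partial$ to a cell $V_\nu$ that contains a vertex of minimal label. For each $\nu$ and each $u\in V_\nu$, choose a point $\psi(u)\in S_\nu$.

\begin{lemma}\label{lem:compare}
W.h.p.\ there is $\lambda$ with $1\le\lambda\lesssim1$ such that the balls of radius $\lambda$ around the points $\psi(u)$ cover $S$, and
$$
d_S(\psi u,\psi v)\le\lambda\,d(u,v),\qquad d(u,v)\lesssim1+d_S(\psi u,\psi v)\qquad\text{for all }u,v\in V(Q).
$$
Moreover (R1) holds with a constant $\lesssim1$, and $|\tau|\gtrsim N$.
\end{lemma}

\begin{proof}
The covering property holds because the sets $S_\nu$ cover $S$ and have diameter $\lesssim1$.

\emph{Edges of $Q$ are short in $S$.} Let an edge join a corner of $u$ in $I_i$ to its successor in $I_j$. All labels between the two corners are at least $\ell(u)-1$. By \eqref{eq:labels}, $\kappa Z$ exceeds $\ell(u)-L^c$ on the cyclic interval $J_i\cup\dots\cup J_j$, and it is within $L^c$ of $\ell(u)$ on $J_i$ and $J_j$. So $d^\circ\lesssim1$ between $J_i$ and $J_j$. An edge to $\partial$ is treated in the same way, using two corners of minimal label. This gives the first inequality.

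\emph{Cells that meet in $S$ are close in $Q$.} By \eqref{eq:schaeffer}, neighbors in $T$ are at distance at most 3 in $Q$, so each $V_\nu$ has diameter $\lesssim1$. If two cells meet in $\mathcal T$, their nodes are at distance at most 2 in $\tau$, and so the discrete cells are at distance $\lesssim1$. If $d^\circ(s,s')=0$ with $s\in J_i$ and $s'\in J_j$, then \eqref{eq:labels} and \eqref{eq:schaeffer} give $d(V_{\nu_i},V_{\nu_j})\lesssim1$. By part 1 of Lemma \ref{lem:sphere}, $S_\nu\cap S_{\nu'}\ne\emptyset$ therefore implies $d(V_\nu,V_{\nu'})\lesssim1$.

\emph{Counting cells.} By Lemma \ref{lem:sphere} and scaling, balls of $S$ with radius $r\ge1$ have volume $\lesssim r^4$, and volume $\gtrsim r^4$ if $r\le N^{1/4}$. The intervals of one cell have total length $\lesssim1$. Hence such a ball meets $\gtrsim r^4$ cells when $r\le N^{1/4}$. In particular $|\tau|\gtrsim N$.

For an upper bound, note that every ball of radius $r\ge1$ contains $\lesssim r^4$ marks. This follows from Chernoff's bound, applied to balls of dyadic radii centered at marks. No node of $\tau$ has exactly one child, so each node has a leaf within $\log_2|\tau|$ generations below it. The cell of a leaf contains a mark. We have thus assigned to each cell a mark at distance $\lesssim1$, and each mark is used $O(\log N)$ times. Hence a ball of radius $r\ge1$ meets $\lesssim r^4$ cells.

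\emph{Conclusion.} A geodesic of length at most 1 in $S$ meets $\lesssim1$ cells. These are closed sets covering a connected set, so their intersection graph is connected. Cutting an arbitrary geodesic into such segments gives the second inequality. The two inequalities and the cell counts give the volume bounds in (R1), since $\diam Q\lesssim N^{1/4}$. Finally, every vertex has $\lesssim1$ neighbors and $\lesssim1$ corners in $T$, and each corner emits one edge. So degrees are $\lesssim1$.
\end{proof}

\subsection{Resistances and cutoff functions}\label{sec:res}

Put $z_u=\varphi(\psi(u))\in\Sph$. For $r\ge1$, let $U_{u,r}$ be the image under $\varphi$ of the closed ball of radius $\lambda r$ around $\psi(u)$, and let $\delta_{u,r}$ be its spherical diameter. It contains $z_v$ for every $v\in B(u,r)$. By part 3 of Lemma \ref{lem:sphere} and scaling, there is a constant $c_0$ such that
\begin{equation}\label{eq:fat}
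\delta_{u,r}\ge N^{-c_0},\qquad\text{and}\qquad U_{u,r}\text{ contains a disc of radius }\delta_{u,r}/L .
\end{equation}
We omit $r$ from the notation when $r=1$. The rest is a length--area argument of the kind used for circle packings.

\begin{lemma}\label{lem:area}
Let $r\ge1$. Let $Y$ be a set of vertices at mutual distances at least $r$. For every disc $\Delta\subseteq\Sph$ of radius $s>0$,
$$
\sum_{u\in Y:\ U_{u,r}\cap\Delta\ne\emptyset}\min(1,\delta_{u,r}/s)^2\lesssim1 .
$$
\end{lemma}

\begin{proof}
If several sets $U_{u,r}$ with $u\in Y$ share a point, their centers are at distance $\lesssim r$ in $Q$. By (R1) there are $\lesssim1$ of them. The sets in the sum with $\delta_{u,r}\le2^ks$ lie in a disc of radius $2^{k+1}s$. Comparing areas and using \eqref{eq:fat}, we find that the squares of their diameters add up to $\lesssim4^ks^2$.

The case $k=0$ bounds the terms with $\delta_{u,r}\le s$. For $k\ge1$ it follows that $\lesssim1$ terms have $2^{k-1}s<\delta_{u,r}\le2^ks$. By \eqref{eq:fat}, only $O(\log N)$ values of $k$ occur.
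\end{proof}

\paragraph{Proof of Proposition \ref{prop:regular}.}
Every cell contains a black vertex. For small $\varepsilon$, Lemma \ref{lem:compare} therefore gives the bound on black vertices, as well as (R1).

To prove (R2), fix two vertices $u$ and $v$. Let $\Gamma$ be the union of the shortest arcs from $z_u$ and from $z_v$ to a uniform point of $\Sph$. Let $q_w$ be the probability that $\Gamma$ meets $U_w$. Each arc lies on a great circle whose direction is uniform. Hence $q_w\le c\min(1,\delta_w/s_w)$, where $s_w$ is the distance from $U_w$ to $\{\pm z_u,\pm z_v\}$. Group the vertices $w$ according to the dyadic range of $\max(s_w,N^{-c_0})$. There are $O(\log N)$ groups, and Lemma \ref{lem:area} with $r=1$ applies to each of them. So $\sum_wq_w^2\lesssim1$.

The sets $U_w$ that meet $\Gamma$ cover it, and they include $U_u$ and $U_v$. Their intersection graph is connected, and intersecting sets have centers at distance $\lesssim1$ in $Q$. So there is a random self-avoiding path from $u$ to $v$ that stays within distance $\lesssim1$ of the vertices $w$ with $U_w\cap\Gamma\neq\emptyset$. By (R1) and Cauchy--Schwarz,
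$$
\sum_e\pr(e\text{ is on the path})^2\lesssim\sum_wq_w^2\lesssim1 .
$$
The average of this path is a unit flow from $u$ to $v$, so Thomson's principle gives $\Res(u,v)\lesssim1$.

To prove (R3), we may assume that $r$ is an integer. Let $Y$ be a maximal set of vertices at mutual distances at least $r$. Let $k\lesssim1$ be an integer bounding the sums in Lemma \ref{lem:area}, and put $Y'=Y\cap B(u,(3k+2)r)$. By (R1), $|Y'|\lesssim1$. For each vertex $v$ define
$$
h(v)=\sum_{w\in Y'}\min(1,\delta_v/\delta_{w,r})\ \mathbf 1\{z_v\text{ is within distance }2\delta_{w,r}\text{ of }z_w\}.
$$
By Cauchy--Schwarz and Lemma \ref{lem:area} with $r=1$, we have $\sum_vh(v)^2\lesssim|Y'|^2\lesssim1$. Give each edge $vv'$ the length $h(v)+h(v')$.

We claim that every path $P$ from $B(u,r)$ to the complement of $B(u,(3k+1)r)$ has length at least $1/2$. Let $s$ be the diameter of $\{z_v:v\in P\}$. The path has vertices at distances $r,4r,\dots,(3k+1)r$ from $u$. So $k+1$ distinct vertices $w\in Y'$ have the property that $U_{w,r}$ contains a point $z_v$ with $v\in P$. By the choice of $k$, one of them satisfies $\delta_{w,r}<s$.

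Start at the corresponding vertex $v$, and follow $P$ in a suitable direction until its image is more than $\delta_{w,r}/2$ away from $z_v$. Every step leaves from a vertex $v'$ with $z_{v'}$ within $2\delta_{w,r}$ of $z_w$, and moves the image by at most $\delta_{v'}$. So the terms of $h$ indexed by $w$ add up to at least $1/2$. This proves the claim.

Finally let $f=\max(0,1-2\varrho)$, where $\varrho$ is the distance to $B(u,r)$ for these edge lengths. Then $f=1$ on $B(u,r)$, $f=0$ outside $B(u,(3k+1)r)$, and $\En(f)\lesssim\sum_vh(v)^2\lesssim1$. \qed

\subsection{Pendant copies and 3-connected maps}

Proposition \ref{prop:regular} gives no control of the exact size and no rate of convergence. Pendant copies provide both.

\begin{proposition}\label{prop:amplify}
Let $\varepsilon,A>0$. The following hold for large $n$.
\begin{enumerate}
\item The rooted maps $M$ with $1\le e(M)\le n$ such that $Q(M)$ is not $n^\varepsilon$-good have total weight $\sum\omega(M)\le n^{-A}$.
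\item The rooted 3-connected maps $K$ with $e(K)\le n$ that are not $n^\varepsilon$-good have total weight $\sum x^{v(K)}y^{e(K)}\le n^{-A}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We say that $M$ \emph{appears} at a black vertex $o$ of $T$ if the subtree of the first child of $o$, with $\ell(o)$ subtracted from its labels, is the well labeled tree of $Q(M)$. In that case the corners of the subtree have their successors in the subtree or at $o$. No other corner has its successor in the subtree. So $Q$ contains a copy $Q'$ of $Q(M)$, with one edge doubled, attached to the rest of $Q$ only at $o$.

We claim that if $Q$ is $L$-regular with $L\ge2$, then $Q(M)$ is $cL^6$-good. Distances and resistances in $Q'$ are those of $Q$, and removing the doubled edge at most doubles resistances. This gives (G1) and (G2).

For (G3) put $s=r/(4L)$. If $s<1$, the trivial choice works. Otherwise let $Y\ni o$ be a maximal subset of $V(Q')$ with mutual distances larger than $2s$. If $Y=\{o\}$, then $\diam Q'<r$ and we take $\Phi=0$. If not, the balls $B(w,s)$ with $w\in Y\setminus\{o\}$ are disjoint and lie in $Q'$. By (R1), $|Y|\le2L\,v(Q')/s^4$. Let $\Phi=(f_w)_{w\in Y}$, where $f_w$ is given by (R3) for the ball $B(w,2s)$, so that it vanishes outside $B(w,r/2)$. Then $\Phi$ separates vertices at distance at least $r$, and $\En(\Phi)\le L|Y|\le cL^6e(Q(M))\,r^{-4}$. This proves the claim.

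Suppose that the family in part 1 has weight larger than $n^{-A}$ for infinitely many $n$. Put $N=n^{2A+4}$ and explore $T$ in contour order. At the first visit to a black vertex, a map of the family appears there with conditional probability at least $zn^{-A}$. Whether it does is decided within the next $2n+2$ steps. Hence the probability that $T$ has at least $\sqrt N$ black vertices and no such map appears is at most
$$
(1-zn^{-A})^{\lfloor\sqrt N/(2n+3)\rfloor}\le e^{-cn}=o(\pr(\mathcal A_N)).
$$
Apply Proposition \ref{prop:regular} with exponent $\varepsilon/(14A+28)$. Conditionally on $\mathcal A_N$, w.h.p.\ $Q$ is $n^{\varepsilon/7}$-regular and a map of the family appears. This contradicts the claim, and part 1 follows.

For part 2, start from a rooted 3-connected map $K$. Fill the two corners of the root edge with arbitrary maps, and replace every other edge by a network with filled corners. The maps $M$ obtained have total weight $zW^2x^{v(K)-1}y^{e(K)-1}$, and different $K$ give different $M$. The inserted objects have finite mean size. By Markov's inequality, at least half of this weight is carried by maps with $e(M)\le c\,e(K)$.

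For such a map, Lemmas \ref{lem:inherit} and \ref{lem:retract} show that if $Q(M)$ is $L$-good and $L$ is large, then $K$ is $(2L^2)^8$-good. So part 2 follows from part 1, applied with $cn$, $\varepsilon/20$ and $A+1$.
\end{proof}

\section{Proofs of the results on planar maps}

We first record a criterion that will also serve for planar graphs.

\begin{lemma}\label{lem:criterion}
Let $H_n$ be random connected planar multigraphs with $\Theta(n)$ vertices and between $n/2$ and $3n$ edges, and let $X_0$ be a uniform vertex. Suppose that, for every $\varepsilon>0$ and $L=n^\varepsilon$:
\begin{enumerate}
\item w.h.p.\ the degrees are at most $L$, and (G2) and (G3) hold;
\item for every deterministic sequence $r_n\ge1$, w.h.p.\ $|B(X_0,r_n)|\le Lr_n^4$.
\end{enumerate}
Then the conclusions of Theorems \ref{thm:global} and \ref{thm:local} hold for $H_n$.
\end{lemma}

\begin{proof}
By the commute time identity, all hitting times are $O(nL)$. The cover time is at most a logarithmic factor larger than the maximal hitting time, and is at least that hitting time. Up to constants, the mixing time lies between the relaxation time and the maximal hitting time \cite{LP}. By the theorem of Spielman and Teng \cite{ST}, a planar graph with $\Theta(n)$ vertices and degrees at most $L$ has spectral gap $O(L/n)$. This gives Theorem \ref{thm:global}.

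For Theorem \ref{thm:local}, take $L=t^\varepsilon$, which is allowed since $t\ge n^\eta$. The uniform law is at most a constant times the stationary law. By Lemma \ref{lem:walk}, outside the exceptional events in the hypotheses,
\begin{equation}\label{eq:final}
\begin{gathered}
\pr\Big(\max_{s\le t}d(X_0,X_s)\ge t^{1/4+2\varepsilon}\Big)\le ct^{-7\varepsilon},\qquad
\pr\big(d(X_0,X_t)\le t^{1/4-2\varepsilon}\big)\le ct^{-4\varepsilon},\\
p_{2t}(X_0,X_0)\le ct^{-1+3\varepsilon},\qquad
\pr\big(p_{2t}(X_0,X_0)<\tfrac14t^{-1-10\varepsilon}\big)\le ct^{-7\varepsilon}.
\end{gathered}
\end{equation}
For the last estimate, the first one and Markov's inequality show that $\pr_{X_0}(X_t\in B(X_0,t^{1/4+2\varepsilon}))\ge1/2$, except with probability $ct^{-7\varepsilon}$. The third bound of Lemma \ref{lem:walk} then applies. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:maps}.}
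Take $a=b$, so that $(x,y,z)=(1,1/4,1/12)$. Up to constants, there are $12^nn^{-5/2}$ rooted maps and $4^nn^{-5/2}$ rooted 3-connected maps with $n$ edges \cite{Tu1}. By Proposition \ref{prop:amplify}, both random maps in the statement are $n^\varepsilon$-good with probability $1-O(n^{-A})$, for all $\varepsilon$ and $A$. Lemma \ref{lem:criterion} applies. \qed

\paragraph{Proof of Theorem \ref{thm:uipq}.}
We use a quantitative form of a coupling from \cite{CLG}. By \cite{CMM}, the UIPQ is obtained by joining corners to their successors in an infinite labeled tree. This tree has a spine, with independent critical geometric Galton--Watson trees grafted on both sides of each spine vertex. Its label increments are independent and uniform in $\{-1,0,1\}$.

Let $t\ge3$. Let $w$ be the first spine vertex with label $-3t$, and let $T'$ be the tree obtained by deleting the descendants of $w$. An edge between two vertices with labels larger than $-3t$ cannot pass over a corner of $w$. So $(T',w)$ determines the ball of radius $2t$ around the root edge. It determines the same ball in every finite tree obtained from $T'$ by grafting a tree at $w$.

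A given pair $(T',w)$ with $k$ edges has probability $12^{-k}$. A uniform labeled tree with $n\ge k$ edges arises from this pair by grafting with probability $3^{-k}\mathrm{Cat}_{n-k}/\mathrm{Cat}_n\ge12^{-k}$, where $\mathrm{Cat}_n$ is the Catalan number. For $k<n/2$ these events are disjoint. Moreover, except with probability $O(1/t)$, the vertex $w$ has height at most $t^4$ and $T'$ has at most $t^{10}$ edges.

Take $n=t^{11}$. It follows that the UIPQ can be coupled with a uniform rooted quadrangulation with $n$ faces so that the balls of radius $2t$ agree with probability $1-O(1/t)$. The finite map is $t^\varepsilon$-good with probability $1-O(1/t)$, and its root vertex has the stationary law. Hence \eqref{eq:final} holds for the UIPQ, outside an event of probability $O(1/t)$.

These error probabilities are summable along $t=2^j$. The theorem follows from the Borel--Cantelli lemma, since $p_{2t}(X_0,X_0)$ and $\max_{s\le t}d(X_0,X_s)$ are monotone in $t$. \qed

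\section{Proofs of the results on planar graphs}

We now choose $a$ and $b$ as in \eqref{eq:match}, and verify the two hypotheses of Lemma \ref{lem:criterion} for $G_n$.

\subsection{The network decomposition}

\begin{lemma}\label{lem:shallow}
For every $\varepsilon>0$, the following hold w.h.p.\ in $G_n$.
\begin{enumerate}
\item Every 3-connected component is $n^\varepsilon$-good.
\item Degrees are $O(\log n)$, and in every embedding every face has $O(\log n)$ vertices.
\item The block tree and all Tutte trees have diameter $O(\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following first moment bound. Suppose that the connected planar graphs with some marked substructure have an exponential generating function whose value at $\rho$ is $s$. Then the expected number of such substructures in $G_n$ is $O(n^{7/2}s)$.

Graphs with a marked 3-connected component, rooted and embedded as $K$, are counted up to a constant factor by $C^\bullet(x)^{v(K)}D(C^\bullet(x))^{e(K)}$. The value of this series at $\rho$ is $x_0^{v(K)}y_0^{e(K)}$. Since $e(K)\le3n$, part 1 follows from Proposition \ref{prop:amplify} and \eqref{eq:match}.

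The bound on degrees is due to McDiarmid and Reed \cite{MR}. If some embedding has a face with $k$ vertices, we may join a new vertex $n+1$ to any non-empty subset of them. This produces $2^k-1$ connected planar graphs, from each of which the original graph can be recovered. So the event has probability at most $c_{n+1}/((2^k-1)c_n)=O(n2^{-k})$.

Part 3 is close to estimates in \cite{CFGN}, and we include a short proof. Graphs with two marked vertices separated by a chain of $k$ blocks are counted by $C^\bullet\cdot(C^\bullet B''(C^\bullet))^k$. The value at $\rho$ decays exponentially in $k$, because $x_0B''(x_0)<1$. This settles the block tree.

For Tutte trees, let $N_s$, $N_h$ and $E=D-N_s$ count respectively series networks, networks with a 3-connected core, and non-series networks. The classical equations \cite{BGW,GNR} can be written as
$$
N_s=\frac{xE^2}{1-xE},\qquad D=\frac{E}{1-xE},\qquad E=2e^{N_s+N_h}-1-N_s ,
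$$
where $N_h$ is a series in $x$ and $D$ with non-negative coefficients. Thus $E=\Psi(x,E)$, where $\Psi$ has non-negative coefficients. Since $E'(x_0)\le D'(x_0)<\infty$ and $E'=\Psi_x+\Psi_EE'$, we have $\Psi_E<1$ at $x_0$.

Non-series networks with a marked subnetwork at depth $k$ of this recursion are counted by $\Psi_E^kE$. Each level of the recursion accounts for at most three nodes of a path in the Tutte tree. A block with a marked edge is a non-series network whose poles are the ends of that edge. So the first moment bound again decays exponentially in $k$.
\end{proof}

By Lemma \ref{lem:retract}, every 3-connected component $K$ is then an $O(\log n)$-retract of $G_n$. The next lemma reduces distances and resistances in $G_n$ to those in its components.

\begin{lemma}\label{lem:chain}
Assume the conclusions of Lemma \ref{lem:shallow}. For all vertices $u$ and $v$,
$$
d(u,v)\le c\log^3n\,\Big(1+\max_Kd_K(g_Ku,g_Kv)\Big),\qquad
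\Res(u,v)\le c\log^4n\,\Big(1+\max_K\Res_K(g_Ku,g_Kv)\Big),
$$
where $K$ ranges over the 3-connected components.
\end{lemma}

\begin{proof}
Follow the block tree from $u$ to $v$. In each block that is not a single edge, take a shortest path in the Tutte tree from a node containing the entry vertex to a node containing the exit vertex. Choose one endpoint of each virtual edge on this path. Together with the cut vertices, this gives a sequence of $O(\log^2n)$ vertices from $u$ to $v$. Consecutive terms lie in a common edge, bond, polygon or 3-connected component.

In the first three cases they lie on a common face, so they are at distance $O(\log n)$. In the last case they are equal or adjacent in $K$ to $g_Ku$ and $g_Kv$ respectively, and an edge of $K$ corresponds to a path of length $O(\log n)$. Now apply the triangle inequality for $d$ and for $\Res$, together with \eqref{eq:Lmap}.
\end{proof}

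\subsection{Volumes of balls and proof of the main results}

\begin{lemma}\label{lem:volume}
Let $X_0$ be a uniform vertex of $G_n$, let $r=r_n\ge1$ be deterministic, and let $\varepsilon>0$. Then w.h.p.\ $|B(X_0,r)|\le n^\varepsilon r^4$.
\end{lemma}

\begin{proof}
By \cite{GNR}, the largest 3-connected component $K$ has $(0.7346\ldots+o(1))n$ vertices in probability. We may thus assume that $v(K)>0.7n$, so that every piece has fewer than $n/2$ vertices.

We first bound the piece containing $X_0$. Consider the piece of an edge, and suppose that it has $s\ge1$ vertices. The piece, together with its poles and an edge between them, is a connected planar graph on $s+2$ vertices with a marked oriented edge. The rest of $G_n$, with the piece replaced by an edge, is such a graph on $n-s$ vertices. These two graphs determine $G_n$, up to the presence of the edge between the poles. So the expected number of such pieces is at most
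$$
c\,\frac{s\,c_{s+2}}{(s+2)!}\cdot\frac{n\,c_{n-s}}{(n-s)!}\cdot\frac{n!}{c_n}=O(ns^{-5/2}).
$$
The same count applies to the pieces of vertices. Therefore $X_0$ lies in a piece with more than $k$ vertices with probability $O(k^{-1/2})+o(1)$.

Now condition on $K$, on the unordered collections of vertex pieces and edge pieces, and on the piece containing $X_0$ together with its position. The other vertex pieces are placed uniformly at random, and so are the other edge pieces. Hence the piece at any other position has expected size $O(1)$.

The function $g_K$ does not increase distances. So $B(X_0,r)$ lies in the pieces of the vertices of $B_K(g_KX_0,r)$ and of the edges incident to them. If $K$ is $n^{\varepsilon/4}$-good, which holds w.h.p., there are $O(n^{\varepsilon/2}r^4)$ such pieces. Markov's inequality completes the proof.
\end{proof}

\paragraph{Proof of Theorems \ref{thm:global} and \ref{thm:local}.}
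The second hypothesis of Lemma \ref{lem:criterion} is Lemma \ref{lem:volume}. For the first, apply Lemma \ref{lem:shallow} with $\varepsilon/2$. It bounds the degrees, and Lemma \ref{lem:chain} then gives (G2) with $L=n^\varepsilon$.

It remains to check (G3). Put $r'=r/(2c\log^3n)$, with $c$ as in Lemma \ref{lem:chain}. If $r'<1$, the trivial choice works. Otherwise, for each 3-connected component $K$, let $\Phi_K$ be the function given by (G3) for the radius $r'$, and put
$$
\Phi=(\Phi_K\circ g_K)_K .
$$
If $d(u,v)\ge r$, then Lemma \ref{lem:chain} gives a component $K$ with $d_K(g_Ku,g_Kv)\ge r'$, and so $\|\Phi(u)-\Phi(v)\|\ge1$. The 3-connected components have $O(n)$ edges in total. By \eqref{eq:Lmap},
$$
\En(\Phi)\le c\log^2n\sum_Kn^{\varepsilon/2}e(K)\,(r')^{-4}\le n^\varepsilon e(G_n)\,r^{-4}
$$
for large $n$. Both theorems now follow from Lemma \ref{lem:criterion}. \qed

\end{document}
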